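\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Prym}{\mathcal P^d_{g,r}}

\begin{document}

\title{The fibres of the Prym maps of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Prym map for coverings $D\to C$ of any degree $d$, any
monodromy and any ramification degree $r$, and we determine all the triples
$(d,g(C),r)$ for which some fibre has positive dimension. For $d\ge3$ and
$g(C)\ge2$ there are exactly six. In particular, every fibre is finite as soon
as $g(D)\ge 2g(C)+3$. The main tool is a slope inequality that holds for all
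generalized Prym varieties. As an application we prove the modified Xiao
conjecture for every fibration whose general fibre is not birational to its
image in the moving part of its Jacobian.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\pi:D\to C$ be a morphism of degree $d\ge2$ between smooth irreducible
complex projective curves. Denote by $g\ge1$ the genus of $C$ and by $r$ the
degree of the ramification divisor, so that $D$ has genus
\[
\gamma=d(g-1)+1+\frac r2 .
\]
We always assume $\gamma\ge2$. The Prym variety $P(D,C)=(\ker\Nm_\pi)^0$
inherits a polarization from $JD$. Let $\mathcal R^d_{g,r}$ be the moduli space
of \emph{all} such coverings. It is a finite union of Hurwitz spaces, indexed
by the monodromy and the ramification profile. On each of them
$\pi\mapsto P(D,C)$ is a morphism to a moduli space of polarized abelian
varieties. Together these morphisms form the Prym map $\Prym$.

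For $d=2$ much is known about the fibres. In the \'etale case they are
described in low genus by Donagi \cite{donagi}, and those of positive dimension
are determined in high genus by Naranjo \cite{naranjo}. In the ramified case the
map is injective for $r\ge6$ (Ikeda \cite{ikeda}, Naranjo and Ortega
\cite{no}). Frediani, Naranjo and Spelta \cite{fns} describe the generic fibre
whenever it has positive dimension; see also \cite{gs}. For $d\ge3$ the known
results concern particular monodromy groups. Cyclic coverings are studied in
\cite{lo1}, \cite{bnos} and \cite{bs}, mostly at the generic point or over
hyperelliptic curves. Non-cyclic \'etale triple coverings in genus $2$ are
studied in \cite{lo2}.

Here we treat all degrees, all monodromy groups and all fibres at once.

\begin{teo}\label{main}
The Prym map $\Prym$ has only finite fibres, except in the following cases:
\begin{enumerate}
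\item[a)] $d=2$ and $r\le4$;
\item[b)] $d\ge3$, $g=1$ and $r\le6$;
\item[c)] $(d,g,r)$ is one of the six triples
\[
(3,2,0),\ (3,2,4),\ (3,3,0),\ (3,4,0),\ (4,2,0),\ (5,2,0).
\]
\end{enumerate}
Conversely, there are fibres of positive dimension in every case of a) and c).
In b) there are such fibres for $r\le4$ and all $d$, and for $r=6$ and $d=3$.
In particular all the fibres are finite if $\gamma\ge2g+3$, and this bound is
sharp.
\end{teo}

Thus the list is exact for $g\ge2$. For $g=1$ it is exact as a list of values
of $r$; we do not decide which degrees occur when $r=6$.

The question is tied to a problem on fibred surfaces. Let $f:S\to B$ be a
non-isotrivial fibration with general fibre $D$ of genus $\gamma\ge2$. Its
relative irregularity $q_f=q(S)-g(B)$ is the dimension of the fixed part
$A\subset JD$. Xiao conjectured that $q_f\le\frac{\gamma+1}2$. Pirola
\cite{pirola} and Albano and Pirola \cite{ap} found counterexamples in the
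fibres of Prym maps. Barja, Gonz\'alez-Alonso and Naranjo \cite{bgn} then
proposed the bound $q_f\le\frac\gamma2+1$, and proved it when $D$ has maximal
Clifford index. We show that no Prym map can produce a counterexample to it, and
we find the genera in which the original bound can fail for this reason.

\begin{teo}\label{xiao}
Assume that the Abel--Jacobi map $D\to JD/A$ is not birational onto its image.
Then $q_f\le\frac{\gamma+1}2$, unless $(\gamma,q_f)$ is $(4,3)$, $(6,4)$ or
$(10,6)$. In particular $q_f\le\frac\gamma2+1$.
\end{teo}

The three exceptions occur in \cite{pirola} and \cite{ap}. Our method says
nothing about the conjecture when $D\to JD/A$ is birational onto its image.

The usual approach to finiteness is through the differential of the Prym map.
We use a global argument instead. For a family of coverings over a complete
curve, with $g\ge2$, let $\lambda$ and $\lambda_P$ be the degrees of the Hodge
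bundles of the base curves and of the Prym varieties. We prove that
\[
\lambda_P\ \ge\ \frac{(d-1)\bigl((d-2)(g-1)-3\bigr)}{3dg}\,\lambda .
\]
The same argument applies to the generalized Prym variety $P_\rho$ attached to a
Galois covering and a rational representation $\rho$ of its group.

\begin{teo}\label{general}
Let $G\ne1$ be a finite group, $p$ the least prime dividing $|G|$, and $\rho$ a
faithful rational representation of $G$. Assume that $P_\rho$ is constant along
a non-isotrivial family of $G$-coverings of curves of genus $g\ge2$. Then:
\begin{enumerate}
\item[a)] $(p-2)(g-1)\le3$;
\item[b)] if $g\ge16$ and the general base curve is not hyperelliptic, the
coverings are \'etale and $-1\in\rho(G)$.
\end{enumerate}
\end{teo}

The slope inequality gives no information for $g=1$. In that case the fixed
part has dimension $\gamma-1$, so $\gamma\le7$ by Xiao \cite{xiao}. The genera
$5$, $6$, $7$ are listed as open in \cite{mvz}, and we exclude them by a local
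computation. For Teichm\"uller curves this was done by M\"oller \cite{moller}
and, in genus $5$ with a computer search, by Aulicino and Norton \cite{an}.

Section 1 fixes the notation and recalls the results that we use. Section 2
contains the slope inequality, the proof of Theorem \ref{general} and the case
$d\ge5$, $g\ge2$. Sections 3, 4 and 5 deal with the degrees $2$, $3$ and $4$,
and section 6 with elliptic base curves. Section 7 gives the examples that
complete the proof of Theorem \ref{main}. Theorem \ref{xiao} is proved in
section 8.

\section{Preliminaries}

\subsection{Families of coverings}\label{families}
A fibre of positive dimension contains a curve. Hence it gives a
non-isotrivial family of coverings over a smooth curve, with constant Prym
variety. We shrink the base and make finite base changes without further
comment. In particular we can pass to the Galois closures.

So consider a family of connected Galois coverings $Z\to C$ with group $G$,
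where $g\ge2$. Let $s_1,\dots,s_n$ be the branch points and
$\sigma_1,\dots,\sigma_n\in G$ the local monodromies. The family extends over a
smooth projective curve $B$ to an admissible $G$-covering
$\mathcal Z\to\mathcal C'$ of the stable $n$-pointed model $\mathcal C'$
(\cite{acv}, \cite{br}).

At a node $\nu$ of a fibre, $\mathcal C'$ has local equation
$xy=\tau^{t_\nu}$. We denote by $\sigma_\nu\in G$ the monodromy along the
vanishing cycle. We call $\nu$ a \emph{tail node} if it cuts off a subcurve of
arithmetic genus $0$, and then $I(\nu)$ is the set of markings on that subcurve.

Let $f:\mathcal C\to B$ be the stable model without markings, and put
\[
\lambda=\deg f_*\omega_f,\qquad h_i=\deg s_i^*\omega_f,\qquad
\psi_i=\deg s_i^*\omega_{\mathcal C'/B}.
\]
Let $\delta$ be the degree on $B$ of the boundary class of
$\overline{\mathcal M}_g$. The pull-back formulas for the forgetful maps
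\cite[Chapter XVII]{acg} give
\begin{equation}\label{forget}
\delta=\sum_{\nu\text{ not tail}}t_\nu,\qquad
\psi_i=h_i+\sum_{\nu\text{ tail},\ i\in I(\nu)}t_\nu .
\end{equation}
If $f$ is not isotrivial, then $\lambda>0$, and $h_i>0$ by Arakelov's theorem.
If $f$ is isotrivial we can assume that it is a product. Then
$\lambda=\delta=0$ and $h_i\ge0$, with equality only if $s_i$ is constant.

Let $\rho$ be a rational representation of $G$ and $\Lambda$ an invariant
lattice. The abelian variety $P_\rho=\operatorname{Hom}_G(\Lambda,JZ)^0$ depends
up to isogeny only on $\rho$. Its Hodge bundle is the $G$-invariant part of the
tensor product of $\rho$ with the Hodge bundle of $\mathcal Z$. The degree
$\lambda_\rho$ of this bundle is additive in $\rho$. Since the Hodge class is
ample on the Satake compactification, $\lambda_\rho\ge0$, with equality if and
only if $P_\rho$ is constant.

If $\rho=\mathbb Q[G/H]$, then $P_\rho$ is isogenous to the Jacobian of
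$D=Z/H$. Removing the trivial summand we get the \emph{standard} representation,
of dimension $d-1$, which gives $P(D,C)$. We write $\lambda_P$ for its degree.
It is faithful when $Z$ is the Galois closure of $D\to C$.

\subsection{Fibred surfaces}
We will use the following results.

\begin{teo}\label{slope}
Let $f$ be a non-isotrivial family of stable curves of genus $g\ge2$ over a
smooth projective curve, with smooth general fibre.
\begin{enumerate}
\item[a)] {\rm(\cite{ch}, \cite{xiao})} $\delta\le(8+\frac4g)\lambda$, and
equality implies that the general fibre is hyperelliptic.
\item[b)] {\rm(\cite[Theorem 3]{xiao})} If $q_f>0$ then $\delta\le8\lambda$,
and equality implies $q_f=1$.
\item[c)] {\rm(\cite{lz})} If $g\ge16$ and the general fibre is not
hyperelliptic, then $\delta\le8\lambda$.
\end{enumerate}
\end{teo}

These are often stated for $\omega_f^2=12\lambda-\delta$.

\begin{teo}\label{known}
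Let $f$ be a non-isotrivial fibration with general fibre $D$ of genus
$\gamma\ge2$. Then $q_f\le\gamma-\operatorname{Cliff}(D)$ {\rm(\cite{bgn})}. If
$D$ is a smooth plane quintic, then $q_f\le4$ {\rm(\cite{fnp})}. If $D$ is
hyperelliptic, then $q_f\le\frac{\gamma+1}2$ {\rm(\cite{cai})}.
\end{teo}

\subsection{Sections in genus two and three}
If $n\ge2$, let $t$ be the sum of the $t_\nu$ over the tail nodes with
$1,2\in I(\nu)$. We say that $s_1$ and $s_2$ are \emph{conjugate} if
$h^0(C,\mathcal O_C(s_1+s_2))=2$ on the general fibre. Among three distinct
points there is always a pair that is not conjugate.

\begin{lemma}\label{sections}
Assume that $f$ is not isotrivial.
\begin{enumerate}
\item[a)] If $g=2$, then $4h_i\ge\lambda$.
\item[b)] If $g=2$ and $s_1,s_2$ are not conjugate, then $h_1+h_2\ge\lambda+t$.
\item[c)] If $g=2$ and $s_1,s_2$ are conjugate, then $h_1=h_2$ and
$3h_1\ge\lambda+t$.
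\item[d)] If $g=3$ and $s_1,s_2$ are not conjugate, then
$3(h_1+h_2)>\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal C_i$ be the stable model marked by $s_i$ alone. Its dualizing
sheaf is the pull-back of $\omega_f$, and $s_i$ lies in its smooth locus.
Suppose that the general fibre of a subbundle $M\subset f_*\omega_f$ has
vanishing orders $a_1<\dots<a_k$ at $s_i$. Filtering by the order of vanishing
and taking leading coefficients, we get
\begin{equation}\label{jets}
\deg M\le\sum_j(a_j+1)\,h_i .
\end{equation}
For $g=2$ and $M=f_*\omega_f$ the orders are $(0,1)$ or $(0,2)$, which gives a).

Let $N$ be the kernel of $f_*\omega_f\to s_1^*\omega_f$, so that
$\deg N\ge\lambda-h_1$. On $\mathcal C_1$ we have $s_1\cdot s_2=t$, and local
sections of $N$ are sections of $\mathcal L=\omega_{\mathcal C_1/B}(-s_1)$. In
b) the map $N\to s_2^*\mathcal L$ is not zero, so $\deg N\le h_2-t$. In c) the
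sections of $N$ vanish along $s_2$. Hence the non-zero map
$N\to s_1^*\mathcal L$ has at least $t$ zeros, and $\deg N\le2h_1-t$. Moreover
$h_1=h_2$ because the hyperelliptic involution extends to $\mathcal C$.

In d) the vanishing orders of $H^0(K_C-s_1)$ at $s_2$ are $(0,a)$, and those of
$H^0(K_C-s_2)$ at $s_1$ are $(0,a')$, with $a,a'\le3$. By \eqref{jets},
\[
\lambda\le h_1+(a+2)h_2,\qquad \lambda\le h_2+(a'+2)h_1 .
\]
If $a=a'=3$, then $s_1+3s_2\sim K_C\sim3s_1+s_2$. So $2s_1\sim2s_2$ is a
$g^1_2$ and $K_C\sim4s_2$, which gives the absurd $s_1\sim s_2$. Hence one of
$a,a'$ is at most $2$, and adding the two inequalities gives d).
\end{proof}

\section{A slope inequality for Prym varieties}

We keep the notation of \ref{families}. If $\rho(\sigma)$ has eigenvalues
$e^{2\pi i\theta_j}$ with $0\le\theta_j<1$, we define the \emph{weight} of
$\sigma$ as
\[
w_\rho(\sigma)=6\sum_j\theta_j(1-\theta_j).
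\]
It is additive in $\rho$, and invariant under conjugation and inversion of
$\sigma$. For a permutation with cycles of lengths $e_1,\dots,e_k$, in the
permutation representation or in the standard one, the weight is
\begin{equation}\label{perm}
w(\sigma)=\sum_j\Bigl(e_j-\frac1{e_j}\Bigr)\le d-\frac1d .
\end{equation}

The next formula is a form of the equivariant Grothendieck--Riemann--Roch
computation of Hodge classes; compare \cite{br} and, for \'etale double
coverings, \cite{fl}. We include a short proof.

\begin{prop}\label{formula}
For every rational representation $\rho$ we have
\begin{equation}\label{star}
\begin{split}
12\lambda_\rho={}&12\lambda\dim\rho+\sum_iw_\rho(\sigma_i)h_i
-\sum_{\nu\text{ not tail}}w_\rho(\sigma_\nu)t_\nu\\
&+\sum_{\nu\text{ tail}}\Bigl(\sum_{i\in I(\nu)}w_\rho(\sigma_i)
-w_\rho(\sigma_\nu)\Bigr)t_\nu .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
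By Artin's induction theorem, the character of $\rho$ is a rational linear
combination of permutation characters. So we can assume
$\rho=\mathbb Q[G/H]$. Then $\mathcal D=\mathcal Z/H\to\mathcal C'$ is an
admissible covering of degree $d=\dim\rho$. We mark on $\mathcal D$ all the
preimages of the $s_i$.

For a family of stable pointed curves, Mumford's formula says that twelve times
the Hodge degree equals $\kappa-\sum\psi_i+\sum t_\nu$. Here $\kappa$ is the
self-intersection of the logarithmic dualizing sheaf. This sheaf pulls back from
$\mathcal C'$ to $\mathcal D$, so $\kappa$ is multiplied by $d$. A cycle of
length $e$ of $\sigma_i$ gives a marking of $\mathcal D$ with cotangent degree
$\psi_i/e$. A cycle of length $e$ of $\sigma_\nu$ gives a node with exponent
$t_\nu/e$. Therefore
\[
12\lambda_\rho=12d\lambda+\sum_iw(\sigma_i)\psi_i-\sum_\nu w(\sigma_\nu)t_\nu,
\]
and we conclude by \eqref{forget}.
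\end{proof}

The last sum in \eqref{star} comes from the collisions of branch points. The
next lemma shows that it has a sign.

\begin{lemma}\label{subadd}
For all $\sigma,\sigma'\in G$ we have
$w_\rho(\sigma\sigma')\le w_\rho(\sigma)+w_\rho(\sigma')$.
\end{lemma}

\begin{proof}
Define $\phi:[0,\infty)\to\mathbb R$ by
$\phi(2\sin\pi\theta)=6\theta(1-\theta)$ for $0\le\theta\le\frac12$, and
$\phi=\frac32$ on $[2,\infty)$. With $\beta=\frac12-\theta$, the derivative of
$\phi$ at $2\sin\pi\theta$ is $6\beta/(\pi\sin\pi\beta)$, which increases with
$\beta$. So $\phi$ is concave and non-decreasing, and $\phi(0)=0$.

For a matrix $M$, let $\Phi(M)$ be the sum of the values of $\phi$ at the
singular values of $M$. For such a $\phi$, Rotfel'd's inequality
\cite[Theorem IV.2.14]{bhatia} says that $\Phi(M+M')\le\Phi(M)+\Phi(M')$. With
respect to a $G$-invariant metric we have
$w_\rho(\sigma)=\Phi(\rho(\sigma)-1)$. Now write
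\[
\rho(\sigma\sigma')-1=(\rho(\sigma)-1)\rho(\sigma')+(\rho(\sigma')-1)
\]
and note that multiplying by a unitary matrix does not change $\Phi$.
\end{proof}

\begin{teo}\label{ineq}
Let $m_\rho=\max_Gw_\rho$. Then
\begin{equation}\label{basic}
12\lambda_\rho\ \ge\ 12\lambda\dim\rho-m_\rho\,\delta
+\sum_iw_\rho(\sigma_i)h_i .
\end{equation}
If $\rho$ is faithful, $P_\rho$ is constant and the family of coverings is not
isotrivial, then $f$ is not isotrivial.
\end{teo}

\begin{proof}
The vanishing cycle of a tail node $\nu$ bounds a disc that contains exactly the
branch points $s_i$ with $i\in I(\nu)$. So $\sigma_\nu^{\pm1}$ is a product of
conjugates of these $\sigma_i$. By Lemma \ref{subadd} the last sum in
\eqref{star} is non-negative, and \eqref{basic} follows.

If $f$ is a product and $\lambda_\rho=0$, then $\sum w_\rho(\sigma_i)h_i\le0$.
The weights $w_\rho(\sigma_i)$ are positive because $\rho$ is faithful. So all
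the $s_i$ are constant, and the family of coverings is isotrivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The restriction of $\rho$ to $\langle\sigma\rangle$ is a sum of cyclotomic
representations $\mathbb Q(\zeta_m)$, where $m$ divides $|G|$. By \eqref{perm}
and M\"obius inversion, the weight of $\sigma$ on $\mathbb Q(\zeta_m)$ is
\[
\varphi(m)-\frac1m\prod_{\ell\mid m,\ \ell\text{ prime}}(1-\ell).
\]
This is $0$ for $m=1$, and at most $(1+\frac1m)\varphi(m)$ in general. Hence
$m_\rho\le(1+\frac1p)\dim\rho$. Theorems \ref{ineq} and \ref{slope} a) give
$12\le(1+\frac1p)(8+\frac4g)$, which is a).

In b) we have $\delta\le8\lambda$ by Theorem \ref{slope} c). Moreover
$w_\rho(\sigma)\le\frac32\dim\rho$, with equality only if $\rho(\sigma)=-1$.
Since $\lambda$ and the $h_i$ are positive, \eqref{basic} forces $n=0$ and
$-1\in\rho(G)$.
\end{proof}

For the standard representation, \eqref{perm}, \eqref{basic} and Theorem
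\ref{slope} a) give
\begin{equation}\label{prym}
\begin{split}
12\lambda_P&\ge(d-1)\Bigl(12\lambda-\frac{d+1}d\,\delta\Bigr)
+\sum_iw(\sigma_i)h_i\\
&\ge\frac{4(d-1)}{dg}\bigl((d-2)(g-1)-3\bigr)\lambda+\sum_iw(\sigma_i)h_i .
\end{split}
\end{equation}

\begin{cor}\label{first}
If a non-isotrivial family of coverings with $g\ge2$ has constant Prym variety,
then $(d-2)(g-1)\le3$. If equality holds, the coverings are \'etale and the base
curves are hyperelliptic. In particular, if $d\ge5$ then $(d,g,r)=(5,2,0)$.
\end{cor}

\section{Case $d=2$}\label{two}

This case is known, and we recall the argument. Let $\eta$ be the line bundle of
degree $\frac r2$ that defines the covering. By \cite{mp}, the codifferential of
the Prym map is the multiplication map
\[
\operatorname{Sym}^2H^0(K_C+\eta)\longrightarrow H^0(2K_C+2\eta).
\]
For $r\ge6$ it is surjective, since line bundles of degree at least $2g+1$ are
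normally generated. Hence the fibres are finite.

For $r\le4$ we use the construction of \cite[section 7]{mumford}, as in
\cite{no}. Fix general polynomials $F_1,F_2$ of positive degrees with sum
$2g+2$, and let $C_u$ be the curve $y^2=F_1(x)F_2(ux)$. Adjoining $\sqrt{F_1}$
gives a covering with $r=0$ if the degrees are even, and with $r=2$ if they are
odd. If they are even, adjoining $\sqrt{xF_1}$ gives $r=4$. The Prym variety is
isogenous to the product of the Jacobians of the two curves $y^2=F_i(x)$,
respectively $y^2=xF_i(x)$. An isogeny class contains only countably many
polarized abelian varieties, so the Prym variety is constant. On the other hand
$C_u$ varies with $u$.

\section{Case $d=3$, $g\ge2$}

Fix a non-isotrivial family of triple coverings with constant Prym variety. By
Corollary \ref{first} we have $g\le4$. We will need the dihedral construction
used in \cite{ap}.

\begin{lemma}\label{dihedral}
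Let $Z\to C$ be a cyclic triple covering of a hyperelliptic curve. Assume that
either $g=4$ and the covering is \'etale, or $g=3$ and it is branched at two
conjugate points. Then $Z\to\PP$ is the Galois closure of the projection of a
smooth plane quartic $X$ from a point $x\in X$, and $P(Z,C)$ is isogenous to
$JX\times JX$.

In a non-isotrivial family of such coverings with constant Prym variety, $X$ is
constant and $x$ takes infinitely many values.
\end{lemma}

\begin{proof}
Let $C^0$ be the complement of the branch locus and $\iota$ the hyperelliptic
involution. The quotient $C^0/\iota$ is simply connected, so $\iota$ acts as
$-1$ on $H^1(C^0,\mathbb Z/3)$. Hence $Z\to\PP$ is Galois with group $S_3$.

Let $X$ be the quotient of $Z$ by a transposition. Then $P(Z,C)$ is isogenous to
$JX\times JX$. The triple covering $X\to\PP$ has either ten simple branch
points, or eight simple ones and one of total ramification. So $X$ has genus
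$3$ and a base point free $g^1_3$. Thus it is not hyperelliptic, and the pencil
is $|K_X-x|$ for a unique $x$. The last assertion follows from Torelli's
theorem, since $(X,x)$ determines $Z\to C$.
\end{proof}

\begin{prop}\label{cyclic}
If the coverings are cyclic, then $(g,r)$ is $(2,0)$, $(2,4)$, $(3,0)$ or
$(4,0)$.
\end{prop}

\begin{proof}
We have $r=2n$, $n\ne1$ and $w(\sigma_i)=\frac83$. So \eqref{prym} reads
\[
\sum_ih_i\le\Bigl(\frac4g-1\Bigr)\lambda .
\]
For $g=4$ we get $n=0$. For $g=2$ and $n\ge3$, two branch points are not
conjugate, and Lemma \ref{sections} b) gives $\sum h_i>\lambda$. So $n\le2$.

Let $g=3$ and $n\ge2$. By Lemma \ref{sections} d) any two branch points are
conjugate. So $n=2$ and Lemma \ref{dihedral} applies. The projection from $x$
has a point of total ramification, that is, $x$ lies on an inflectional tangent
of $X$. Only finitely many points do, a contradiction.
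\end{proof}

\begin{teo}\label{three}
If $g\ge2$ and $\mathcal P^3_{g,r}$ has a fibre of positive dimension, then
$(g,r)$ is $(2,0)$, $(2,4)$, $(3,0)$ or $(4,0)$.
\end{teo}

\begin{proof}
It remains to consider the monodromy group $S_3$. Let $Z$ be the Galois closure
and $C'=Z/A_3$. Suppose that $D\to C$ has $s$ simple branch points and $m$
points of total ramification. Then $C'$ has genus $2g-1+\frac s2\ge3$, and the
cyclic covering $Z\to C'$ has $2m$ branch points. Its Prym variety is isogenous
to $P(D,C)^2$, hence constant. Proposition \ref{cyclic} gives $m=0$, $g=2$ and
$s\le2$.

Suppose $s=2$. Then $C'$ has genus $4$, so it is hyperelliptic by Corollary
\ref{first}, and Lemma \ref{dihedral} applies to $Z\to C'$. Let
$\Gamma\cong S_3$ be the Galois group of $Z$ over $\PP$. The involution of $C'$
over $C$ is different from the hyperelliptic one, commutes with it, and lifts to
$Z$. So $\Gamma$ has index $2$ in a group of automorphisms of $Z$.

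Since $S_3$ has trivial centre and no outer automorphisms, this group is
$\Gamma\times\mathbb Z/2$. The second factor induces a non-trivial automorphism
of $X$ that preserves $|K_X-x|$, and therefore fixes $x$. Again only finitely
many points $x$ are possible, a contradiction. So $s=0$ and $(g,r)=(2,0)$.
\end{proof}

\section{Case $d=4$, $g\ge2$}

Fix a non-isotrivial family of coverings of degree $4$ with constant Prym
variety. By Corollary \ref{first} we have $g=2$, so $\delta\le10\lambda$. We
will use the sign character as well as the standard representation. Put
$v=w-\frac12w_{\sgn}$. The weights are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
\text{cycle type}&(2)&(3)&(2,2)&(4)\\ \hline
\text{contribution to }r&1&2&2&3\\
w&\frac32&\frac83&3&\frac{15}4\\
v&\frac34&\frac83&3&3
\end{array}
\]

\begin{lemma}\label{border}
If $r>0$, there are exactly two branch points, and they are simple and
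conjugate. Moreover $t>0$ and $\lambda_{\sgn}=0$.
\end{lemma}

\begin{proof}
Put $W=\sum w(\sigma_i)$, so that $W\ge\frac54r$. By \eqref{prym},
\begin{equation}\label{four}
\sum_iw(\sigma_i)h_i\le\frac32\lambda .
\end{equation}
If two branch points, say $s_1$ and $s_2$, are not conjugate, then parts a) and
b) of Lemma \ref{sections} give
\[
\sum_iw(\sigma_i)h_i\ge\frac W4\lambda+\frac32\Bigl(h_1+h_2-\frac\lambda2\Bigr)
\ge\frac{W+3}4\lambda+\frac32t .
\]
Since $W\ge3$, this forces $W=3$ and $t=0$. If $n=2$ and the branch points are
conjugate, Lemma \ref{sections} c) gives $W\le\frac92$. If $n=1$, then $r\le3$.
As $r$ is even, $r=2$ in all cases.

Now take \eqref{star} for the standard representation, and subtract one half of
\eqref{star} for the sign. The term in $\lambda$ is $30\lambda$. Since $v\le3$,
the nodes that are not tail nodes contribute at least
$-3\delta\ge-30\lambda$. For $n=1$ there are no tail nodes, and we get
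$-6\lambda_{\sgn}\ge v(\sigma_1)h_1>0$, which is absurd. So there are two
simple branch points, and
\begin{equation}\label{sign}
0\ge-6\lambda_{\sgn}\ge\frac34(h_1+h_2)-\frac32t .
\end{equation}
Hence $t>0$. By the first part of the proof, $s_1$ and $s_2$ are conjugate.

Now \eqref{sign} gives $t\ge h_1$, and \eqref{four} gives $\lambda\ge2h_1$. On
the other hand $3h_1\ge\lambda+t$ by Lemma \ref{sections} c). Therefore $t=h_1$,
and $\lambda_{\sgn}=0$ by \eqref{sign}.
\end{proof}

\begin{teo}\label{degfour}
If $g\ge2$ and $\mathcal P^4_{g,r}$ has a fibre of positive dimension, then
$(g,r)=(2,0)$.
\end{teo}

\begin{proof}
Assume $r>0$, so that Lemma \ref{border} applies and $\gamma=6$. Write $C$ as
$y^2=F(x)$, with $\deg F=6$ and $s_1,s_2$ over $x=\infty$. The double covering
attached to the sign is branched at $s_1+s_2$. So it is obtained by adjoining
$\sqrt{F_1}$, where $F=F_1F_2$ and both factors have odd degree. Its Prym
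variety is isogenous to $JX_1\times JX_2$, where $X_i$ is the curve
$y^2=F_i(x)$. Since $\lambda_{\sgn}=0$, both $X_i$ are constant.

Since $t>0$, some fibre of $\mathcal C'$ has a rational tail carrying $s_1$ and
$s_2$. The hyperelliptic involution acts on this tail and fixes the node and one
other point. So exactly one Weierstrass point specializes to the tail. Say it
lies over the root $u$ of $F_1$. Then the cross-ratio of $\infty$, $u$ and any
two other roots of $F$ degenerates. As $X_1$ is constant, this forces
$\deg F_1=1$. As $X_2$ is constant, we can choose the coordinate $x$ so that
$F_2$ is constant. Hence $u$ is the only branch point of $D\to\PP$ that moves.

Let $\Delta\subset D$ be the preimage of the Weierstrass point over $u$. It
consists of four simple ramification points of $D\to\PP$. The Kodaira--Spencer
class $\xi$ of $D$ is a combination of the Schiffer variations at these points,
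with non-zero coefficients. So, as a quadratic form on $H^0(K_D)$, it is the
pull-back of a non-degenerate form under the evaluation map
\[
H^0(K_D)\longrightarrow H^0(K_D|_\Delta)\cong\mathbb C^4 .
\]
The image has codimension $k=h^0(\Delta)-1$, so $\xi$ has rank at least $4-2k$.

On the other hand $\xi$ annihilates the Prym differentials, and on $H^0(K_C)$ it
is a Schiffer variation. Thus it has rank $1$, and $k\ge2$. By Clifford's
theorem $D$ is hyperelliptic. This contradicts Theorem \ref{known}, because the
fixed part has dimension at least $4>\frac72$.
\end{proof}

\section{Case $g=1$}

In this case the Prym variety has dimension $\gamma-1$, and $r\le6$ means
$\gamma\le4$. So it is enough to prove the following.

\begin{teo}\label{one}
A non-isotrivial fibration of genus $\gamma$ with $q_f=\gamma-1$ has
$\gamma\le4$.
\end{teo}

Assume by contradiction that $\gamma\ge5$. By Theorem \ref{known}, the general
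fibre is trigonal and not hyperelliptic. Let $k$ be an algebraic closure of
$\mathbb C(B)$, with a non-zero $\mathbb C$-derivation $c\mapsto\dot c$. We view
the generic fibre $D$ as a curve over $k$. The fixed part gives a hyperplane
$V\subset H^0(K_D)$ that is stable under the Gauss--Manin connection $\nabla$.

Trigonal deformations of rank one are studied by Beorchia, Pirola and Zucconi
\cite{bpz}. We start from the same first order description, and then use the
full stability of $V$.

\subsection{A lifting of the derivation}
The Kodaira--Spencer class $\xi$ is not zero and annihilates $V$. By Noether's
theorem it defines a non-zero quadratic form on $H^0(K_D)$, which is therefore
the square of an equation $\ell$ of $V$. So the point $[\ell]$ lies on all the
quadrics that contain the canonical curve. These quadrics cut out the trigonal
scroll \cite[Chapter III]{acgh}. Hence
\[
V_0:=H^0(K_D-\Delta)\subset V
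\]
for some divisor $\Delta$ of the $g^1_3$. Let $z$ be a function with polar
divisor $\Delta$, and let $P_j$ be the space of polynomials in $k[z]$ of degree
at most $j$.

Let $a\ge b\ge1$ be the invariants of the scroll, so that $a+b=\gamma-2$, and
put $m=a-b$. In standard affine coordinates $(z,y)$ on $\mathbb F_m$, the smooth
irreducible curve $D$ has equation
\[
F=f_3y^3+f_2y^2+f_1y+f_0,\qquad f_j\in P_{a+2+(1-j)m}.
\]
Near $z=\infty$ the coordinates are $1/z$ and $y/z^m$. With
$\omega_0=dz/F_y$ we have
\[
H^0(K_D)=(P_a+yP_b)\,\omega_0,\qquad V_0=(P_{a-1}+yP_{b-1})\,\omega_0 .
\]
So $V_0\cdot H^0(K_D)$ has dimension $3(a+b)$, and it equals
$H^0(2K_D-\Delta)$. Hence $\xi$ maps to zero in $H^1(T_D(\Delta))$. This means
that the derivation of $k$ extends to a derivation $\partial$ of $k(D)$ with
poles bounded by $\Delta$.

The Lie derivative $\partial\omega$ of a differential $\omega$ represents
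$\nabla\omega$.

\begin{lemma}\label{lift}
We have $\partial V_0\subset V$ and $\partial V\subset V+k\,dz$, but
$\partial V\not\subset V$.
\end{lemma}

\begin{proof}
For $\omega\in V$ write $\partial\omega=\omega'+dh$, with $\omega'\in V$ and
$h\in k(D)$. Locally $\partial=\partial_0+\vartheta$, where $\partial_0$ is
regular and $\vartheta$ is a section of $T_D(\Delta)$. Then
$\partial\omega=\partial_0\omega+d(\omega(\vartheta))$, so
$h-\omega(\vartheta)$ is regular. Hence $h\in H^0(\Delta)=\langle1,z\rangle$,
and $h$ is constant if $\omega\in V_0$.

Suppose $\partial V\subset V$. Then $\omega(\vartheta)$ is regular for all
$\omega\in V$. So the polar divisor of $\partial$, which is not zero, lies in
the base locus of $V$. Since $K_D$ is very ample, it is a single reduced point
$x$, and $V=H^0(K_D-x)$. If $\omega$ vanishes at $x$ to order $j\ge2$, then
$\partial\omega$ vanishes to order exactly $j-2$. So only odd orders occur in
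$V$. The gap sequence at $x$ is then $1,2,4,6,\dots,2\gamma-2$. This is absurd,
since $3$ would be a non-gap and $6$ a gap.
\end{proof}

\subsection{The equations}
Put $U=V/\omega_0$ and $L(h)=\partial(h\omega_0)/\omega_0$. Then
$L(h)=\partial h+\alpha h$, where $\alpha=L(1)$. Since $a\ge2$ and $b\ge1$, the
elements $\alpha$, $L(z)$ and $L(y)$ lie in $U$. So we can write
\[
\alpha=\alpha_0+\alpha_1y,\qquad \partial z=L(z)-z\alpha=p_0+p_1y,\qquad
L(y)=\varepsilon_0+\varepsilon_1y,
\]
with coefficients in $k[z]$.

Write $U=P_{a-1}+yP_{b-1}+kQ$, with $Q\in\langle z^a,z^by\rangle$. By Lemma
\ref{lift} we have $L(Q)\in cF_y+U$ with $c\ne0$. In the basis $1,y,y^2$ of
$k(D)$ over $k(z)$, the coefficient of $y^2$ is $0$ in $L(z^j)$, and it is
$jz^{j-1}p_1$ in $L(z^jy)$. In $F_y$ it is $3f_3\ne0$. So $Q$ involves $z^by$,
and $p_1\ne0$. Then $L(zy)\notin U$, which forces $b=1$.

After adding a multiple of $z^m$ to $y$ and rescaling $F$, we can assume
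\[
Q=zy,\qquad U=P_{a-1}+yP_1,\qquad f_3=-p_1 .
\]
The condition on $L(zy)=y\,\partial z+zL(y)$ becomes
\begin{equation}\label{cong}
2f_2+3(p_0+z\varepsilon_1)\in P_1,\qquad f_1+3z\varepsilon_0\in P_{a-1}.
\end{equation}

Consider the polynomial vector field
$\mathcal X=(\partial z)\partial_z+(L(y)-y\alpha)\partial_y$. We have
$\dot F+\mathcal XF=HF$, where $H$ is a polynomial of degree at most $1$ in $y$.
Up to sign, $\omega_0$ is the residue of $dz\wedge dy/F$. Taking the Lie
derivative gives $\alpha=\operatorname{div}\mathcal X-H$, that is,
\[
H=p_0'+\varepsilon_1-2\alpha_0-(f_3'+3\alpha_1)y ,
\]
where a prime denotes $d/dz$. Put $f_{-1}=f_4=0$. For $0\le j\le3$, the
coefficient of $y^j$ in $\dot F+\mathcal XF=HF$ gives
\begin{equation}\tag{$E_j$}
\begin{split}
\dot f_j+p_0f_j'+\bigl((j-1)\varepsilon_1-(j-2)\alpha_0-p_0'\bigr)f_j
+(j+1)\varepsilon_0f_{j+1}\quad&\\
=f_3f_{j-1}'-\bigl(f_3'+(4-j)\alpha_1\bigr)f_{j-1}&.
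\end{split}
\end{equation}

We call a root $\zeta\in k$ of $f_3$ \emph{invariant} if
$\dot\zeta=p_0(\zeta)$.

\begin{lemma}\label{root}
If $\zeta$ is an invariant root, then $f_3'(\zeta)+i\alpha_1(\zeta)=0$ for some
$i\in\{1,2,3\}$.
\end{lemma}

\begin{proof}
If $f_j(\zeta)=f_{j+1}(\zeta)=0$, the left side of $(E_j)$ vanishes at $\zeta$.
So if the conclusion fails, $(E_3)$, $(E_2)$ and $(E_1)$ give in turn
$f_2(\zeta)=f_1(\zeta)=f_0(\zeta)=0$. Then $z-\zeta$ divides $F$, a
contradiction.
\end{proof}

\subsection{Genus at least six}
The coefficient of $y$ in $L(z^j)$ is $z^{j-1}(jp_1+z\alpha_1)$, and it lies in
$P_1$ for $j<a$. If $a\ge4$, then $3p_1+z\alpha_1=0$ and $2p_1+z\alpha_1$ is
constant. This gives $p_1=0$, which is false.

Let $a=3$, that is $\gamma=6$. From $L(z^2)=z(2L(z)-z\alpha)\in U$ we get
$2L(z)-z\alpha\in\langle1,z,y\rangle$. Hence $z\alpha\in U$, and so
\[
\alpha\in\langle1,z,y\rangle,\qquad
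\partial z\in-\tfrac12z\alpha+\langle1,z,y\rangle .
\]
Thus $\alpha_1\in k$, $f_3'=\frac12\alpha_1$ and $p_0\in P_2$. By \eqref{cong},
$f_2\in P_2$ and $f_1\in P_3$. Then $\deg f_0\ge6$, since otherwise $D$ would be
singular at the point $1/z=y/z^2=0$.

The left side of $(E_1)$ has degree at most $4$. If $\alpha_1=0$, the right side
is $f_3f_0'$, of degree at least $5$. So $\alpha_1\ne0$, and after a translation
of $z$ we have $f_3=\frac12\alpha_1z$. Now $(E_1)$ says that
$zf_0'-7f_0\in P_4$, so $f_0\in k^*z^7+P_4$. The coefficient of $z^6$ in $(E_0)$
then gives $p_0(0)=0$. So $0$ is an invariant root, against Lemma \ref{root}.

\subsection{Genus five}
Now $a=2$ and $U=\langle1,z,y,zy\rangle$. Let $A_0$, $B_0$ and $B_1$ be the
coefficients of $z$ in $\alpha_0$, $\varepsilon_0$ and $\varepsilon_1$. We have
\[
p_0\in-A_0z^2+P_1,\qquad f_3\in z\alpha_1+P_1,
\]
and by \eqref{cong}
\[
f_2\in\tfrac32(A_0-B_1)z^2+P_1,\qquad f_1\in-3B_0z^2+P_1 .
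\]
As before, smoothness at infinity gives $\deg f_0\ge4$. The left side of $(E_1)$
has degree at most $3$. If $\deg f_0=5$, the coefficient of $z^6$ in $(E_0)$
gives
\begin{equation}\label{AB}
A_0+B_1=0 .
\end{equation}

\emph{Assume first that $\alpha_1\in k$.} Then $\mu:=f_3'$ lies in $k$. Since
$D$ does not contain the fibre $z=\infty$, we have $\deg f_0=5$. The coefficient
of $z^5$ in $(E_1)$ gives $3\alpha_1=4\mu$. Moreover $\mu\ne0$, since otherwise
the right side of $(E_1)$ would have degree $4$. We translate $z$ so that
$f_3=\mu z$. Then $(E_1)$ says that $f_0$ has no term in $z^4$.

By \eqref{AB}, the coefficient of $z^2$ in $(E_3)$ reads
$-2A_0\mu=-A_0\mu$. So $A_0=B_1=0$. The coefficient of $z^4$ in $(E_0)$ now
gives $p_0(0)=0$. So $0$ is an invariant root, against Lemma \ref{root}.

\emph{Assume now that $\deg\alpha_1=1$.} After rescaling $y$ and $F$ and
translating $z$, we have
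\[
\alpha_1=z+\kappa,\qquad f_3=z^2+\kappa z+\mu,\qquad \kappa,\mu\in k .
\]
Write $f_0=\sum c_iz^i$. The right side of $(E_1)$ is
$f_3f_0'-(5z+4\kappa)f_0$. Its coefficient of $z^5$ gives $c_4=\kappa c_5$, so
$c_5\ne0$ and \eqref{AB} holds. Adding $y_0\in k$ to $y$ replaces $(A_0,B_1)$ by
$(A_0-y_0,B_1+y_0)$, so we can assume $A_0=B_1=0$. The coefficient of $z^3$ in
$(E_2)$ then reads $3B_0=6B_0$, so $B_0=0$.

Thus $p_0,f_1,f_2\in P_1$ and $\alpha_0,\varepsilon_0,\varepsilon_1\in k$. The
left side of $(E_1)$ now lies in $P_1$, and this gives
\[
f_0\in c_5\Bigl(z^5+\kappa z^4+\frac52\mu z^3+\frac12\kappa\mu z^2\Bigr)+P_1 .
\]
Write $p_0=uz+v$. By $(E_0)$, the polynomial $R$ in brackets satisfies
$\dot R+p_0R'-5uR\in P_1$. The coefficients of $z^4$, $z^3$ and $z^2$ give in
turn
\begin{equation}\label{ode}
\dot\kappa=u\kappa-5v,\qquad \dot\mu=2u\mu-\frac85\kappa v,\qquad
v\,(25\mu-4\kappa^2)=0 .
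\end{equation}
By Lemma \ref{root}, every invariant root belongs to the set
\[
\Sigma=\Bigl\{-\frac23\kappa,\ -\frac34\kappa,\ -\frac45\kappa\Bigr\}.
\]

If $v\ne0$, then \eqref{ode} shows that $\kappa\ne0$ and that $-\kappa/5$ is an
invariant root, a contradiction.

If $v=0$, then \eqref{ode} shows that both roots of $f_3$ are invariant. They
lie in $\Sigma$ and their sum is $-\kappa$, so $\kappa=0$ and $f_3=z^2$. The
coefficient of $z$ in $(E_3)$ gives $f_2(0)=0$. Then $D$ is singular at the
point $z=1/y=0$. This contradiction completes the proof of Theorem
\ref{one}.\qed

\section{The fibres of positive dimension}

Section \ref{two}, Corollary \ref{first} and Theorems \ref{three},
\ref{degfour} and \ref{one} prove the first part of Theorem \ref{main}. Section
\ref{two} also gives the converse for $d=2$. The remaining examples come from
standard constructions; compare \cite{pirola}, \cite{ap} and \cite{bnos}.

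Let $g=1$. Simply branched coverings exist in every degree, and they depend on
$r$ moduli. For $r=2$ and $r=4$, their Prym varieties lie in moduli spaces of
dimension $1$ and $3$ respectively. So the fibres have positive dimension.

For a cyclic covering, put $n_\chi=\dim H^0(K_D)_\chi$. The periods of $P(D,C)$
vary in a product of domains. A pair of distinct conjugate characters
contributes the dimension $n_\chi n_{\bar\chi}$, and a character of order $2$
contributes $\frac12n_\chi(n_\chi+1)$. The Chevalley--Weil formula gives the
following values.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
(d,g,r)&(n_\chi)_{\chi\ne1}&\text{moduli of coverings}&\text{period domain}\\
\hline
(3,1,6)&(1,2)&3&2\\
(3,2,0)&(1,1)&3&1\\
(3,2,4)&(2,2)&5&4\\
(3,3,0)&(2,2)&6&4\\
(4,2,0)&(1,1,1)&3&2\\
(5,2,0)&(1,1,1,1)&3&2
\end{array}
\]
In each row the fibres have positive dimension.

The triple $(3,4,0)$ is realized by an example of Albano and Pirola. Project a
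general plane quartic $X$ from a general point $x\in X$. The Galois closure $Z$
is an \'etale cyclic triple covering of a hyperelliptic curve of genus $4$, with
Prym variety isogenous to $JX\times JX$. Since $\operatorname{Aut}(Z)$ is
finite, $Z$ determines $x$ up to finitely many choices. So moving $x$ gives a
curve in a fibre of $\mathcal P^3_{4,0}$. This completes the proof of Theorem
\ref{main}.

\section{Fibres of the Prym map and Xiao's conjecture}

\begin{proof}[Proof of Theorem \ref{xiao}]
Since $f$ is not isotrivial, $JD/A\ne0$. Let $C$ be the normalization of the
image of $D$ in $JD/A$. We get a non-isotrivial family of coverings $D\to C$,
with $d\ge2$ and $g\ge1$. The projection $JD\to JD/A$ factors through the norm
map, so $P(D,C)\subset A$. A fixed abelian variety has only countably many
abelian subvarieties, hence $P(D,C)$ is constant. We have
\[
q_f=\gamma-g+q',\qquad\text{where } q'=\dim\Nm(A)<g .
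\]
Moreover $\Nm(A)$ lies in the fixed part of the family of the curves $C$.

Assume $q'>0$. Then $g\ge2$, and the family of the curves $C$ is not isotrivial
by Theorem \ref{ineq}. The first inequality in \eqref{prym} gives
\[
\delta\ge\frac{12d}{d+1}\lambda\ge8\lambda ,
\]
and $\delta=8\lambda$ is possible only if $d=2$ and $r=0$. By Theorem
\ref{slope} b) we conclude that $d=2$, $r=0$ and $q'=1$. Hence
$q_f=\frac{\gamma+1}2$.

Assume $q'=0$. Then
\[
2q_f-\gamma=(d-2)(g-1)+\frac r2-1 .
\]
On the list of Theorem \ref{main} this number is at most $1$, except for the
triples $(d,1,6)$, $(3,2,4)$, $(5,2,0)$ and $(3,4,0)$. For these it equals $2$,
and $\gamma$ is $4$, $6$, $6$ and $10$ respectively.
\end{proof}

\begin{remark}
Suppose that $q_f>0$ and that the map from $D$ to the dual of $A$ is not
birational onto its image. Then $D$ covers a curve of genus at least $q_f$ with
degree at least $2$, so $q_f\le\frac{\gamma+1}2$ by the Riemann--Hurwitz
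formula. Hence, in a counterexample to the modified Xiao conjecture, the general
fibre must be birational to its image both in the fixed part and in the moving
part of its Jacobian.
\end{remark}

\end{document}
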